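\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\gr}{{\mathfrak g}}
\newcommand{\diver}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Entropy dissipative schemes beyond the Kuznetsov rate]{Entropy dissipative
G-stable approximations of degenerate convection-diffusion equations beyond the
Kuznetsov rate}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Fully discrete schemes of arbitrary order are constructed for scalar, possibly strongly
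degenerate convection-diffusion equations on the $d$-dimensional torus, including scalar
conservation laws. The schemes are conservative, uniquely solvable for all step sizes, and
satisfy a cell entropy inequality for every convex entropy. They are obtained by writing the
equation for the subgraph of the solution, where it has a quadratic structure, and by applying
central differences and a G-stable time discretization. For all initial data of bounded
variation, the scheme of order $p$ is shown to converge to the entropy solution in $L^1$ with
the rate $h^{p/(p+1)}$. Trigonometric differentiation yields the optimal rate $h$.
These rates exceed Kuznetsov's rate $h^{1/2}$ for conservation laws and the smaller rates known
for degenerate diffusion. The price is one additional variable. Even so, for conservation laws
the accuracy $\eps$ is reached with $\eps^{-(d+2)-o(1)}$ operations, compared to
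$\eps^{-2(d+1)}$ for monotone schemes.
\end{abstract}

\keywords{G-stability, entropy dissipation, scalar conservation laws, degenerate diffusion
equations, kinetic formulation, error estimates.}

\subjclass[2020]{65M15, 65M12, 35L65, 35K65, 47H05.}

\maketitle


\section{Introduction}

Solutions to nonlinear transport and diffusion equations conserve mass and dissipate
entropies, and often they are not smooth. One would like to have numerical schemes of high order
which inherit this structure and whose accuracy can be proved without assuming more regularity
than the solution has. In this paper, we construct such schemes for
\begin{equation}\label{1.eq}
  u_t+\diver f(u)=\diver(B(u)\na u)\quad\mbox{in }\T^d,\ t>0,\quad u(0)=u_0,
\end{equation}
where the matrix $B=\sigma\sigma^\top$ may degenerate in an arbitrary way. Examples are scalar
conservation laws, the porous-medium equation, and sedimentation models.

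Dahlquist's G-stability \cite{Dah78} shows that certain multistep methods dissipate a quadratic
energy. J\"ungel and Mili\v{s}i\'c \cite{JuMi15} extended this to nonquadratic entropies of
diffusive equations by taking the square root of the entropy density as the unknown. Their
one-leg schemes dissipate the one entropy used in the transformation, and in general they do not
conserve mass. Their error estimate requires a smooth positive solution and a one-sided
Lipschitz condition.

Error estimates for nonsmooth solutions to \eqref{1.eq} go back to Kuznetsov \cite{Kuz76}. He
proved that monotone schemes for conservation laws converge in $L^1$ with the rate $h^{1/2}$
if $u_0$ has bounded variation. This is sharp for monotone schemes \cite{Sab97,TaTe95}. On
unstructured meshes, the rate $h^{1/4}$ was shown in \cite{CCL94}, and the estimates of
\cite{CoGr96} for higher-order finite elements are no better. Higher rates are available in
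one space dimension, for instance for front tracking \cite{Luc86}. For isotropic degenerate
diffusion, Karlsen, Risebro, and Storr\o sten obtained $h^{1/3}$ if $d=1$ \cite{KRS14} and
$h^{2/(19+d)}$ in general \cite{KRS16}. To our knowledge, no scheme has been proved to converge
faster than $h^{1/2}$ for general fluxes and data of bounded variation when $d\ge 2$, with or
without diffusion. The obstacle is that the properties on which Kuznetsov's argument relies force a
scheme to be of first order \cite{GoLe85,HHL76,Osh84}.

As in \cite{JuMi15}, we change the unknown in order to create a quadratic structure. Let
$0\le u\le 1$ and let $\chi(t,x,\xi)=\mathbf 1_{\{\xi<u(t,x)\}}$. Then
$$
  |u-\tilde u|=\int_0^1(\chi-\tilde\chi)^2d\xi,\qquad
  \eta(u)=\eta(0)+\int_0^1\eta'(\xi)\chi\,d\xi.
$$
Thus the $L^1$ distance becomes quadratic, and {\em all} entropies $\eta$ become linear.
Formally, $Y=\chi$ solves
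\begin{equation}\label{1.lift}
\begin{aligned}
  &Y_t+f'(\xi)\cdot\na Y-\diver(B(\xi)\na Y)=\pa_\xi M,\\
  &M\ge 0,\quad \mu:=-\pa_\xi Y\ge 0,\quad M\mu=|g|^2,\quad\mbox{where }g:=\sigma(\xi)^\top\na Y.
\end{aligned}
\end{equation}
The first line is the kinetic equation of \cite{ChPe03,LPT94}. The second line closes it for
functions $Y$ which need not take only the values zero and one. The resulting operator is
monotone in $L^2$, since any two triples $(g,\mu,M)$ as above satisfy
\begin{equation}\label{1.cone}
  |g-\tilde g|^2-(M-\tilde M)(\mu-\tilde\mu)=M\tilde\mu+\tilde M\mu-2g\cdot\tilde g\ge 0.
\end{equation}
This inequality is pointwise. It survives when $\na$ is replaced by a skew-symmetric difference
operator of any order, and the time derivative can then be discretized by any G-stable method.

Our {\em first result} is that these schemes are uniquely solvable and conservative and that
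they dissipate every convex entropy (Theorem \ref{thm.struct}). The {\em second and main result}
is the $L^1$ error bound $Ch^{p/(p+1)}$ for the scheme of order $p$, and $Ch$ for the
pseudospectral scheme, in every dimension and for all data of bounded variation
(Theorem \ref{thm.rate}). The exponent $p/(p+1)$ is the one known for linear equations with
constant coefficients \cite{BTW75}. Second-order central differences with the two-step BDF method
already give $h^{2/3}$. The {\em third result} is that, for conservation laws, the gain outweighs
the cost of the variable $\xi$ (Corollary \ref{coro.cost}). The results concern scalar
second-order equations; the two model problems of \cite{JuMi15} are not of this type.

Several ingredients are known. For $\sigma=0$, problem \eqref{1.lift} is Brenier's $L^2$
formulation of conservation laws \cite{Bre09}; also see \cite{Per14} and the level-set method of
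\cite{TGO03}. The algebra in \eqref{1.cone} is that behind the monotonicity of the
Derrida-Lebowitz-Speer-Spohn operator \cite{JuPi03,MSS26}. Mollifying $\chi$ and using
$\chi^2=\chi$ is Perthame's idea \cite{Per98}, and completing a square in $\sigma$ is used in
\cite{ChKa06}. What we add is the monotone closure \eqref{1.lift} for $\sigma\neq0$, its
discretization, and the error analysis. The key point is that the doubled error functional is a
square. Its mixed term is bilinear, so all truncation errors can be moved onto the mollifier,
and no bound on the variation of the numerical solution is needed.

Section \ref{sec.main} contains the schemes and the main results. G-stable time discretizations
are studied in Section \ref{sec.g}. Existence and entropy dissipation are shown in Section
\ref{sec.ex}, the convergence rate in Section \ref{sec.rate}, and the operation count in
Section \ref{sec.cost}. The Appendix treats conservation laws on unstructured meshes.


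\section{Main results}\label{sec.main}

\subsection{Entropy solutions}\label{sec.sol}

Let $\T^d=\R^d/{\mathbb Z}^d$, $d\ge1$, and let $u_0$ be measurable with
$\frac14\le u_0\le\frac34$. Any bounded datum can be brought into this range by an affine change of
$u$. We assume that $f':[0,1]\to\R^d$ and $\sigma:[0,1]\to\R^{d\times d}$ are H\"older continuous
with exponent $\theta\in(0,1]$, and we extend them continuously by constants to $\R$. We set
$$
  \nu=1\ \mbox{ if }\sigma\equiv0,\qquad \nu=2\ \mbox{ otherwise},\qquad
  \omega(\eps)=\sup_{|y|\le\eps}\|u_0(\cdot+y)-u_0\|_{L^1(\T^d)}.
$$
We use the following result of Chen and Perthame \cite{ChPe03,ChPe09}. There is a unique entropy
solution $u\in C([0,\infty);L^1(\T^d))$ to \eqref{1.eq}. This means that $u$ is bounded,
$u(0)=u_0$, and there is a vector field $\gr\in L^2_{\rm loc}$ (formally,
$\gr=\sigma(u)^\top\na u$) such that, in the sense of distributions,
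\begin{align}
  &\sum_{i=1}^d\pa_i\int_0^u\psi\,\sigma_{ij}\,d\xi=\psi(u)\gr_j,\quad j=1,\ldots,d,
  \label{2.chain}\\
  &\pa_t\eta(u)+\diver\int_0^u\eta'f'd\xi-\na^2:\int_0^u\eta'B\,d\xi\le-\eta''(u)|\gr|^2
  \label{2.ent}
\end{align}
for all continuous $\psi\ge0$ and all convex $\eta\in C^2(\R)$. The solution operator conserves
mass, obeys the maximum principle, and is a contraction in $L^1(\T^d)$. In particular,
$\frac14\le u\le\frac34$ and $\|u(t,\cdot+y)-u(t)\|_{L^1(\T^d)}\le\omega(|y|)$.

\subsection{The schemes}

Let $1/h$ and $K=1/\ell$ be positive integers, $\T_h=h{\mathbb Z}^d/{\mathbb Z}^d$, and
$I_k=((k-1)\ell,k\ell)$. Let $\HH$ be the space of all $Y=(Y_k(x))$, where $x\in\T_h$ and
$k=1,\ldots,K$. We identify $Y$ with the function on $\T^d\times(0,1)$ that equals $Y_k(x)$ on the
cell $(x+[0,h)^d)\times I_k$. The symbols $(\cdot,\cdot)$ and $\|\cdot\|$ refer to
$L^2(\T^d\times(0,1))$, and $\|\cdot\|_1$, $\|\cdot\|_\infty$ to the corresponding $L^1$ and
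$L^\infty$ norms.

For even $p\ge2$, let $D=(D_1,\ldots,D_d)$ consist of the standard central difference quotients of
order $p$. We also allow $p=\infty$. Then $D_j$ is trigonometric differentiation (with the
highest mode mapped to zero if $1/h$ is even), and $p/(p+1):=1$. In all cases, $D_j$ is
skew-symmetric. Set $v_k=(f(k\ell)-f((k-1)\ell))/\ell$, $\sigma_k=\sigma(k\ell)$, and
$$
  \mu_k(Y)=\frac{Y_k-Y_{k+1}}{\ell},\qquad g_k(Y)=\sigma_k^\top D\,\frac{Y_k+Y_{k+1}}{2},
  \qquad k=1,\ldots,K-1.
$$
We define a multivalued operator $A$ on $\HH$ as follows: $\Xi\in A(Y)$ if and only if there are grid
functions $M_1,\ldots,M_{K-1}$ such that, at every grid point,
\begin{align}
  &\Xi_k=v_k\cdot DY_k-\frac12D\cdot\big(\sigma_kg_k(Y)+\sigma_{k-1}g_{k-1}(Y)\big)
  -\frac{M_k-M_{k-1}}{\ell},\quad 1\le k\le K,\label{2.A}\\
  &M_k\ge0,\quad\mu_k(Y)\ge0,\quad M_k\,\mu_k(Y)=|g_k(Y)|^2,\quad 1\le k\le K-1,\label{2.M}
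\end{align}
with the convention $g_0=g_K=0$ and $M_0=M_K=0$.

The inclusion $Y_t+A(Y)\ni0$ is discretized with step size $\tau>0$ by a general linear method,
\begin{equation}\label{2.scheme}
  Z^n=Uy^n-\tau a\,\Xi^n,\qquad y^{n+1}=Vy^n-\tau b\,\Xi^n,\qquad\Xi_i^n\in A(Z_i^n).
\end{equation}
Here $y^n\in\HH^r$, $Z^n,\Xi^n\in\HH^s$, and $U$, $V$, $a$, $b$ are real matrices. We assume that
the method is {\em G-stable of order $q$} in the sense of Section \ref{sec.g.def}, where the matrix
$G$, the vector $e_0$, and the weights $\gamma_i>0$ are introduced. This class contains the
G-stable second-order one-leg methods of \cite{JuMi15} ($q=2$) and the $s$-stage Gauss and Radau~IIA
methods ($q=s$). Let $Y^0\in\HH$ consist of the cell averages of $\chi(0)$, and set $t_n=n\tau$,
\begin{equation}\label{2.out}
  y^0=e_0Y^0,\qquad Y^n=e_0^\top Gy^n,\qquad
  u^n(x)=\ell\,\#\{k:Y^n_k(x)>\tfrac12\}.
\end{equation}
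For Runge-Kutta methods, $Y^n=y^n$. The simplest example is the midpoint rule
$Y^{n+1}-Y^n+\tau A(\frac12(Y^n+Y^{n+1}))\ni0$. The piecewise constant function $u^n$ is the
approximation of $u(t_n)$.

\subsection{Entropy dissipation}

For a convex function $\eta:[0,1]\to\R$, let $\eta'_k=(\eta(k\ell)-\eta((k-1)\ell))/\ell$. The
discrete entropy density and entropy flux are
$$
  H_\eta[Y]=\eta(0)+\ell\sum_{k=1}^K\eta_k'Y_k,\qquad
  Q_\eta[Y]=\ell\sum_{k=1}^K\eta'_k\Big(v_kY_k-\frac{\sigma_kg_k(Y)+\sigma_{k-1}g_{k-1}(Y)}{2}\Big).
$$

\begin{theorem}[Structure preservation]\label{thm.struct}
For all $h$, $\ell$, $\tau$ and every $y^0\in\HH^r$, scheme \eqref{2.scheme} has a unique solution. The
map $y^n\mapsto y^{n+1}$ is nonexpansive in the G-norm and maps zero to zero. For every convex $\eta$,
\begin{equation}\label{2.cell}
  H_\eta[Y^{n+1}]-H_\eta[Y^n]+\tau D\cdot\sum_{i=1}^s\gamma_iQ_\eta[Z_i^n]\le0
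  \quad\mbox{in }\T_h,
\end{equation}
with equality if $\eta$ is affine. In particular, $\int_{\T^d}H_\eta[Y^n]dx$ is nonincreasing, and
$\bar u^n=\ell\sum_kY_k^n$ satisfies a discrete conservation law.
\end{theorem}

Inequality \eqref{2.cell} concerns $H_\eta[Y^n]$ and not $\eta(u^n)$, which is why it does not conflict
with the order barriers mentioned above. The two quantities agree wherever $Y^n$ is the indicator function of a
subgraph.

\subsection{Convergence rate}

\begin{theorem}[Error estimate]\label{thm.rate}
Let $T>0$ and
$$
  \eps=h^{p/(p+1)}+\tau^{q/(\nu(q+1))}+\ell^{\theta/\nu}.
$$
Then the solution to \eqref{2.scheme}-\eqref{2.out} satisfies, for all $t_n\le T$,
\begin{equation}\label{2.est}
  \|u^n-u(t_n)\|_{L^1(\T^d)}\le4\|Y^n-\chi(t_n)\|^2\le C\big(\eps+\omega(\eps)\big).
\end{equation}
The constant $C$ depends only on $d$, $T$, $p$, the time discretization, and the H\"older norms of
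$f'$ and $\sigma$. In particular, if $u_0\in BV(\T^d)$, $p\le q$, $\tau\le h^\nu$, and
$\ell\le h^{\nu/\theta}$, then
$$
  \|u^n-u(t_n)\|_{L^1(\T^d)}\le C(1+|u_0|_{BV})\,h^{p/(p+1)}.
$$
If $p=\infty$, $\tau\le h^{\nu(q+1)/q}$, and $\ell\le h^{\nu/\theta}$, the same bound holds with the
exponent one.
\end{theorem}

No relation between $h$, $\tau$, and $\ell$ is needed for \eqref{2.est}. The exponent one is optimal.
Indeed, let $f=0$ and $\sigma=0$, and let $u_0-\frac14$ be one half of the indicator function of either
$\{0<x_1<h/2\}$ or $\{h/2<x_1<h\}$. These two stationary solutions have variation one, the same
$Y^0$, and $L^1$ distance $h/2$.

The $L^1$ bound refers to $u^n$. For the conservative variable, \eqref{2.est} gives
$\|\bar u^n-u(t_n)\|_{L^2(\T^d)}^2\le C(\eps+\omega(\eps))$. An output with the exact mass and the exact
bounds is also available. Truncating $u^n$ to $[\inf u_0,\sup u_0]$ does not increase the error. One
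can then add a constant and truncate again so that the mass is correct. This last change has one sign, and hence it
at most doubles the $L^1$ error.

\begin{corollary}[Cost for conservation laws]\label{coro.cost}
Let $\sigma=0$, $\theta=1$, $u_0\in BV(\T^d)$, $p\le q$, and $\tau=\ell=h\le\frac12$. Given $Y^0$, an
approximation of $u(t_n)$ for all $t_n\le T$ with $L^1$ error $O(h^{p/(p+1)})$ can be computed with
$O(h^{-d-2}\log(1/h))$ operations.
\end{corollary}

Since $p$ is arbitrary, the accuracy $\eps$ costs $O(\eps^{-(d+2)-\kappa})$ operations for any
$\kappa>0$. An explicit monotone scheme needs $h\sim\eps^2$ in the worst case, and thus $\eps^{-2(d+1)}$ operations.


\section{General G-stable schemes}\label{sec.g}

\subsection{Definition and examples}\label{sec.g.def}

We call the method \eqref{2.scheme} G-stable of order $q\ge1$ if the following conditions hold. The first
one is the algebraic stability of Burrage and Butcher \cite{BuBu80}.
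\begin{itemize}
\item[(T1)] There are a symmetric positive definite matrix $G\in\R^{r\times r}$ and $\gamma_i>0$ such
that, with $|y|_G^2=y^\top Gy$,
$$
  |Vy+bz|_G^2-|y|_G^2\le2\sum_{i=1}^s\gamma_iz_i(Uy+az)_i\quad\mbox{for all }y\in\R^r,\ z\in\R^s.
$$
\item[(T2)] There are $\tilde\gamma_i>0$ and $c_*>0$ such that
$\sum_i\tilde\gamma_iz_i(az)_i\ge c_*|z|^2$ for all $z\in\R^s$.
\item[(T3)] There are $c_i\in[0,1]$ and $e_0,\ldots,e_q\in\R^r$ such that, for every polynomial $w$ of
degree at most $q$ and $\widehat w(t)=\sum_{j=0}^qe_j\tau^jw^{(j)}(t)$,
\begin{align*}
  (w(t+c_i\tau))_i&=U\widehat w(t)+\tau a\,(w'(t+c_i\tau))_i,\\
  \widehat w(t+\tau)&=V\widehat w(t)+\tau b\,(w'(t+c_i\tau))_i.
\end{align*}
\end{itemize}
Expanding in an orthonormal basis, we see that (T1) and (T2) also hold for $y\in\HH^r$ and $z\in\HH^s$, with
the G-norm $\|y\|_G^2=\sum_{i,j}G_{ij}(y_i,y_j)$. The choice $w=1$ in (T3) gives
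$Ue_0=(1,\ldots,1)^\top$ and $Ve_0=e_0$. We scale $G$ and $\gamma_i$ such that $e_0^\top Ge_0=1$.

If $y$ is replaced by $y+\lambda e_0$ in (T1), the terms quadratic in $\lambda$ cancel. Since
$\lambda\in\R$ is arbitrary, the linear terms must cancel as well, that is,
$e_0^\top G(Vy+bz)=e_0^\top Gy+\sum_i\gamma_iz_i$. Consequently,
\begin{equation}\label{3.cons}
  Y^{n+1}=Y^n-\tau\sum_{i=1}^s\gamma_i\,\Xi_i^n.
\end{equation}

\begin{remark}\rm
(i) The $s$-stage {\em Gauss} and {\em Radau IIA methods} have $r=1$, $G=1$, and $e_0=1$. They satisfy
(T1) and (T2) by \cite[Sections IV.12 and IV.14]{HaWa96}. Being collocation methods, they satisfy (T3)
with $q=s$ and $e_1=\cdots=e_q=0$.

(ii) A {\em one-leg method} reads $\sum_{j=0}^r\alpha_jy_{n+j}+\tau A(\sum_{j=0}^r\beta_jy_{n+j})\ni0$,
where $\sum_j\beta_j=1$. It has the form \eqref{2.scheme} with $s=1$, $y^n=(y_n,\ldots,y_{n+r-1})$, and
$a=\beta_r/\alpha_r$. Condition (T1) is Dahlquist's G-stability, and (T2) means $\beta_r/\alpha_r>0$.
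If the method is of second order, (T3) holds with $q=2$ and $c_1=0$. To see this, we follow \cite{HuSt91}. For a
polynomial $w$ of degree at most two, let $\tilde w$ be the polynomial with
$\sum_j\beta_j\tilde w(t+j\tau)=w(t)$. The order conditions give
$\sum_j\alpha_j\tilde w(t+j\tau)=\tau w'(t)$, so we can take
$\widehat w(t)=(\tilde w(t+j\tau))_{j=0}^{r-1}$. The midpoint rule and the two-step BDF method
are examples; a two-parameter family is derived in \cite[Appendix]{JuMi15}.
\qed
\end{remark}

\subsection{Comparison with an approximate solution}

The next result is a variant of the usual B-convergence argument \cite[Section IV.15]{HaWa96}. The
comparison function solves the inclusion only in a one-sided sense, and its defect $F'$ is not small
pointwise in time.

\begin{proposition}\label{prop.time}
Let $0<\vartheta\le1$, $\tau^q\le\vartheta^{q+1}$, and $\Omega>0$. Assume that
$W\in C^{q+1}([0,\infty);\HH)$ and $F=\frac12\|W\|^2$ satisfy, for all $t\ge0$,
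\begin{align}
  &(\Xi+W'(t),Y-W(t))\ge-\|Y-W(t)\|^2-\Omega-F'(t)\quad\mbox{whenever }\Xi\in A(Y),\label{3.a}\\
  &|F(t)-F(0)|\le\Omega,\quad
  \vartheta^{2j}\|W^{(j)}(t)\|^2+\vartheta^j|F^{(j)}(t)|\le\Omega\quad(1\le j\le q+1).\label{3.b}
\end{align}
Then there are $\tau_0>0$ and $C>0$, depending only on the method and on $T$, such that solutions
to \eqref{2.scheme} with $y^0=e_0Y^0$ and $\tau\le\tau_0$ satisfy
$$
  \|Y^n-W(t_n)\|^2\le C\big(\Omega+\|Y^0-W(0)\|^2\big),\quad t_n\le T.
$$
\end{proposition}

\begin{proof}
Note that $\tau\le\vartheta$. Set $\widehat W^n=\sum_{j=0}^qe_j\tau^jW^{(j)}(t_n)$,
$W^n_i=W(t_n+c_i\tau)$, and $\dot W_i^n=W'(t_n+c_i\tau)$. By (T3), Taylor's formula, and \eqref{3.b},
$$
  W^n=U\widehat W^n+\tau a\dot W^n+\Delta^n,\qquad
  \widehat W^{n+1}=V\widehat W^n+\tau b\dot W^n+\widehat\Delta^n,
$$
where $\|\Delta^n\|+\|\widehat\Delta^n\|\le C(\tau/\vartheta)^{q+1}\sqrt\Omega\le C\tau\sqrt\Omega$.
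The errors $E^n=y^n-\widehat W^n$ and $\Theta^n=-\tau(\Xi^n+\dot W^n)$ solve
$$
  \widetilde Z^n:=Z^n-W^n+\Delta^n=UE^n+a\Theta^n,\qquad E^{n+1}+\widehat\Delta^n=VE^n+b\Theta^n.
$$
The first equation bounds $\|Z^n-W^n\|$ by $C(\|E^n\|+\|\Theta^n\|+\sqrt\Omega)$. Hence \eqref{3.a} yields
\begin{equation}\label{3.stage}
  (\Theta_i^n,\widetilde Z_i^n)\le C\tau\big(\|E^n\|^2+\|\Theta^n\|^2+\Omega\big)+\tau F'(t_n+c_i\tau).
\end{equation}
By (T2), \eqref{3.stage}, and $\tau|F'|\le\Omega$,
$$
  c_*\|\Theta^n\|^2\le\sum_i\tilde\gamma_i\big(\Theta_i^n,\widetilde Z_i^n-(UE^n)_i\big)
  \le C\tau\big(\|E^n\|^2+\|\Theta^n\|^2\big)+C\Omega+C\|\Theta^n\|\,\|E^n\|.
$$
For small $\tau_0$, this gives $\|\Theta^n\|^2\le C(\|E^n\|^2+\Omega)$. We now use (T1) and
\eqref{3.stage}. Removing $\widehat\Delta^n$ from $\|E^{n+1}+\widehat\Delta^n\|_G^2$ costs at most
$C\tau(\|E^n\|^2+\Omega)$, and we arrive at
\begin{equation}\label{3.rec}
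  \|E^{n+1}\|_G^2\le\|E^n\|_G^2+C\tau\big(\|E^n\|_G^2+\Omega\big)+2\tau\sum_i\gamma_iF'(t_n+c_i\tau).
\end{equation}
The last term is estimated only after summation. For $c=c_i\tau$, the Euler-Maclaurin formula and
\eqref{3.b} show that
\begin{align*}
  \bigg|\tau\sum_{m=0}^{n-1}F'(t_m+c)\bigg|
  &\le|F(t_n+c)-F(c)|+C\sum_{j=1}^q\tau^j\sup|F^{(j)}|+CT\tau^q\sup|F^{(q+1)}|\\
  &\le C\Omega.
\end{align*}
Summing \eqref{3.rec} and applying the discrete Gronwall lemma, we find that
$\|E^n\|_G^2\le C(\|E^0\|_G^2+\Omega)$. Since $\|\widehat W^n-e_0W(t_n)\|^2\le C\Omega$ by \eqref{3.b}
and $e_0^\top Ge_0=1$, the claim follows.
\end{proof}


\section{Existence of discrete solutions}\label{sec.ex}

We prove Theorem \ref{thm.struct}. Let $\sum'$ stand for $h^d\ell\sum_{x\in\T_h}\sum_{k=1}^{K-1}$.
After summation by parts, \eqref{2.A} becomes
\begin{equation}\label{4.weak}
  (\Xi,Z)=(v\cdot DY,Z)+{\sum}'\big(g_k(Y)\cdot g_k(Z)-M_k\,\mu_k(Z)\big)\quad\mbox{for all }Z\in\HH.
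\end{equation}

\begin{lemma}\label{lem.A}
The operator $A$ is maximal monotone, $0\in A(0)$, and $(\Xi,Y)=0$ whenever $\Xi\in A(Y)$.
\end{lemma}

\begin{proof}
The second claim is clear, and the third one follows from \eqref{4.weak}, \eqref{2.M}, and the skew-symmetry of
$D$. Consider the multivalued map
$$
  {\mathcal N}(g,\mu)=\{(g,-M):M\ge0,\ M\mu=|g|^2\},\quad g\in\R^d,\ \mu\ge0,
$$
on $\R^{d+1}$. It is monotone by \eqref{1.cone}, which follows from
$M\tilde\mu+\tilde M\mu\ge2(M\mu\tilde M\tilde\mu)^{1/2}=2|g||\tilde g|$. For any
$(z,z_0)\in\R^d\times\R$, the equation $(2g,\mu-M)=(z,z_0)$ is solved by
$$
  g=\frac z2,\qquad\mu=\frac12\Big(\sqrt{z_0^2+|z|^2}+z_0\Big),\qquad
  M=\frac12\Big(\sqrt{z_0^2+|z|^2}-z_0\Big).
$$
Hence ${\mathcal N}$ is maximal monotone by Minty's theorem. By \eqref{4.weak},
$A=v\cdot D+\Lambda^*{\mathcal N}\Lambda$, where $\Lambda Y=(g_k(Y),\mu_k(Y))_{x,k}$ is linear and
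${\mathcal N}$ acts at each $(x,k)$. For $Y_k=-k$, the point $\Lambda Y$ lies in the interior of the
domain of ${\mathcal N}$. Therefore $\Lambda^*{\mathcal N}\Lambda$ is maximal monotone, and adding a
linear monotone map preserves this property \cite[12.43 and 12.44]{RoWe98}.
\end{proof}

{\em Step 1: Solvability.} By (T2), $a$ is invertible, and the stage equations read
\begin{equation}\label{4.stage}
  a^{-1}(Z-Uy^n)+\tau(A(Z_i))_i\ni0.
\end{equation}
We equip $\HH^s$ with the scalar product $\sum_i\tilde\gamma_i(Z_i,\tilde Z_i)$. Then $Z\mapsto a^{-1}Z$ is
strongly monotone. The left-hand side of \eqref{4.stage} is thus maximal monotone and strongly monotone,
and it has exactly one zero $Z^n$. This determines $\Xi^n$ and $y^{n+1}$.

{\em Step 2: Contractivity.} We apply (T1) to the difference of two solutions. The right-hand side
equals $-2\tau\sum_i\gamma_i(\Xi_i^n-\tilde\Xi_i^n,Z_i^n-\tilde Z_i^n)\le0$. Zero is a solution because
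$0\in A(0)$.

{\em Step 3: Entropy inequality.} Let $\Xi\in A(Z)$. We multiply \eqref{2.A} by $\ell\eta'_k$ and sum over $k$:
$$
  \ell\sum_{k=1}^K\eta_k'\,\Xi_k=D\cdot Q_\eta[Z]+\sum_{k=1}^{K-1}M_k(\eta'_{k+1}-\eta'_k).
$$
The last sum is nonnegative for convex $\eta$ and vanishes for affine $\eta$. Together with
\eqref{3.cons}, this gives \eqref{2.cell}. \qed


\section{Convergence rate}\label{sec.rate}

We prove Theorem \ref{thm.rate} by applying Proposition \ref{prop.time} to a mollification of $\chi$. Set
$$
  \vartheta=\eps^\nu,\qquad\delta=\eps^{1/\theta},\qquad\Omega=\eps+\omega(\eps).
$$
By Theorem \ref{thm.struct}, $\|Y^n\|\le C$. It is therefore enough to consider
$\eps\le\min\{\tau_0,\frac1{16}\}$. The definition of $\eps$ implies that
\begin{equation}\label{5.scales}
  h\le\eps,\quad h^p\le\eps^{p+1}\ (\mbox{if }p<\infty),\quad\tau^q\le\vartheta^{q+1},\quad
  \ell\le\delta^\nu\le\delta\le\eps.
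\end{equation}

{\em Step 1: Mollification.} We fix three nonnegative functions with integral one:
$\rho_0\in C_c^\infty(0,1)$, $\varphi\in C_c^\infty(-1,1)$, and a Schwartz function $\rho$ on $\R^d$ whose
Fourier transform (in the angular frequency) is supported in $[-1,1]^d$. One may take for $\rho$ the square of a real
band-limited function. Let $\rho_\eps(y)=\eps^{-d}\rho(y/\eps)$ and
$\varphi_\delta(\xi)=\delta^{-1}\varphi(\xi/\delta)$. For $t\ge0$ and functions $z$ that are periodic in space, define
$$
  \langle z\rangle(t,x)=\int_0^\infty\!\!\int_{\R^d}\frac1\vartheta\rho_0\Big(\frac{t'-t}{\vartheta}\Big)
  \rho_\eps(x-y)z(t',y)\,dy\,dt',\qquad X(t,x,\xi)=\langle\chi(\cdot,\cdot,\xi)\rangle(t,x).
$$
This averaging preserves inequalities and commutes with derivatives. Here $\xi$ ranges over $\R$, and
$X=1$ for $\xi<\frac14$, while $X=0$ for $\xi>\frac34$.

Let $w_\eps(y)=\eps^{-d}(1+|y|/\eps)^{-d-2}$ and first assume that $p<\infty$. Let $L$ be a product of one or two
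factors from among $\pa_i$, $D_i$, and $D_i-\pa_i$, and let $m$ be the number of factors of the first two kinds. Then
\begin{equation}\label{5.L}
  |L\rho_\eps|\le C\eps^{-m}w_\eps,\qquad\int_{\R^d}L\rho_\eps\,dy=0.
\end{equation}
Indeed, by Taylor's formula, $D_i$ and $D_i-\pa_i$ act as $\pa_i$ and $h^p\pa_i^{p+1}$, respectively,
followed by convolution with a signed measure of mass at most $C$ supported in a ball of radius $Ch$. Now
\eqref{5.L} follows from \eqref{5.scales} and the decay of the derivatives of $\rho$. If $p=\infty$, then $X$ is a
trigonometric polynomial in $x$ with frequencies at most $1/\eps<\pi/h$. On $X$ and its derivatives, $D$ then
coincides with $\na$, and we read $D$ as $\na$ in \eqref{5.L}.

Next, we recall Kruzhkov's argument for the continuity in time. Since $\omega(|y|)\le(1+|y|/\eps)\omega(\eps)$, we have
$\|\rho_\eps*u(t)-u(t)\|_{L^1}\le C\omega(\eps)$. The kernels $\na\rho_\eps$ and $\na^2\rho_\eps$ have
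integral zero, so equation \eqref{1.eq} gives
$\|\pa_t(\rho_\eps*u)(t)\|_{L^1}\le C\eps^{-\nu}\omega(\eps)$. Therefore,
\begin{equation}\label{5.mod}
  \|u(t+t',\cdot+y)-u(t)\|_{L^1(\T^d)}\le C(1+|y|/\eps)\,\omega(\eps)\quad\mbox{for }0\le t'\le\vartheta.
\end{equation}
All error terms will be estimated by the following lemma.

\begin{lemma}\label{lem.av}
Let $t\ge0$ and $\lambda>0$. For $x\in\T_h$ and $1\le k\le K$, let $\KK_{x,k}(t',y,\xi)$ be a function which is supported in
$\{t\le t'\le t+\vartheta,\ |\xi-k\ell|\le3\delta\}$ and satisfies
$|\KK_{x,k}|\le\lambda(\vartheta\delta)^{-1}w_\eps(x-y)$. Define $R,c\in\HH$ by
$R_k(x)=\int\KK_{x,k}\,\chi$ and $c_k(x)=\int\KK_{x,k}$, where the integrals are taken over $(t',y,\xi)$. Then
$$
  \|R\|_\infty\le C\lambda,\qquad\|R-c\chi(t)\|_1\le C\lambda\Omega.
$$
\end{lemma}

\begin{proof}
The first bound is immediate. Let $(x',\xi')$ belong to the cell with index $(x,k)$. Since $h\le\eps$ and
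$\ell\le\delta$,
\begin{align*}
  |R_k(x)-c_k(x)\chi(t,x',\xi')|
  \le\frac{C\lambda}{\vartheta\delta}\int_0^\vartheta\!\!\int_{\R^d}\!\int_{-4\delta}^{4\delta}
  &\big|\chi(t+t',x'+y,\xi'+\xi)-\chi(t,x',\xi')\big|\\
  &\times w_\eps(y)\,d\xi\,dy\,dt'.
\end{align*}
The integral of the absolute value on the right-hand side with respect to $(x',\xi')$ is at most
$\|u(t+t',\cdot+y)-u(t)\|_{L^1(\T^d)}+|\xi|$. By \eqref{5.mod}, this is bounded by
$C(1+|y|/\eps)\Omega$. Finally, $\int(1+|y|/\eps)w_\eps\,dy\le C$.
\end{proof}

{\em Step 2: The comparison function.} For $k\in{\mathbb Z}$, define
$$
  \psi_k(\xi)=\frac1\ell\int_{I_k}\varphi_\delta(\zeta-\xi)d\zeta,\qquad
  W_k(t,x)=\int_\R\psi_k(\xi)X(t,x,\xi)d\xi\in[0,1].
$$
Let $W(t)\in\HH$ be the restriction to $x\in\T_h$ and $1\le k\le K$. Lemma \ref{lem.av} applies to $W$ with
$c=1$ and $\lambda=C$. It applies to the time derivatives $W^{(j)}$, $1\le j\le q+1$, with $c=0$ and
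$\lambda=C\vartheta^{-j}$. Thus
\begin{equation}\label{5.W}
  \|W(t)-\chi(t)\|_1\le C\Omega,\qquad\|W^{(j)}\|_\infty\le C\vartheta^{-j},\qquad
  \|W^{(j)}\|_1\le C\vartheta^{-j}\Omega.
\end{equation}
It follows that $\|W^{(j)}\|^2\le C\vartheta^{-2j}\Omega$. By the Leibniz rule, $F=\frac12\|W\|^2$ satisfies
$|F^{(j)}|\le C\vartheta^{-j}\Omega$. Moreover, $\|\chi(t)\|^2=\int_{\T^d}u(t)dx$ is constant in time, and
$|2F(t)-\|\chi(t)\|^2|\le2\|W(t)-\chi(t)\|_1$. This proves \eqref{3.b} with $C\Omega$ in place of $\Omega$.

{\em Step 3: Entropy production of the exact solution.} We introduce
$$
  \kappa_k(\xi)=\varphi_\delta(k\ell-\xi),\qquad
  \widehat\kappa_k(\xi)=\frac1{\ell^2}\int_{I_k}\int_\zeta^{\zeta+\ell}\varphi_\delta(\zeta'-\xi)
  \,d\zeta'd\zeta,\qquad m_k=\min\{\kappa_k,\widehat\kappa_k\},
$$
as well as the differential operators in $(t,x)$ with parameter $\xi$,
$$
  P=\sigma(\xi)^\top\na,\qquad\LL=\pa_t+f'(\xi)\cdot\na-P\cdot P.
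$$

\begin{lemma}\label{lem.N}
There are smooth functions $N_k(t,x)\ge0$, $0\le k\le K$, with $N_0=N_K=0$ and
\begin{equation}\label{5.N}
  \int_\R\psi_k\,\LL X\,d\xi=\frac{N_k-N_{k-1}}{\ell},\quad1\le k\le K.
\end{equation}
Moreover, $\mu_k(W)\ge0$, and $\Gamma_k=\int_\R m_kPX\,d\xi$ satisfies $|\Gamma_k|^2\le N_k\,\mu_k(W)$ for
$1\le k\le K-1$.
\end{lemma}

\begin{proof}
Let $J_k(\xi)=\int_{-\infty}^\xi\kappa_k$ and $N_k=-\int_\R J_k\LL X\,d\xi$. Then
$J_{k-1}-J_k=\ell\psi_k$, which gives \eqref{5.N}. The function $\LL X$ vanishes for
$\xi\notin[\frac14,\frac34]$, and on this interval $J_0=1$ and $J_K=0$. Hence $N_K=0$, and $N_0=0$ by
\eqref{1.eq}. We apply \eqref{2.ent} to a convex function $\eta$ with $\eta'=J_k$ and average:
$$
  N_k\ge\langle\kappa_k(u)|\gr|^2\rangle\ge\langle m_k(u)|\gr|^2\rangle\ge0.
$$
Since $\int_{-\infty}^u(\psi_k-\psi_{k+1})d\xi=\ell\,\widehat\kappa_k(u)$, we also have
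$\mu_k(W)=\langle\widehat\kappa_k(u)\rangle\ge\langle m_k(u)\rangle\ge0$. The chain rule \eqref{2.chain}
shows that $\Gamma_k=\langle m_k(u)\gr\rangle$, and the Cauchy-Schwarz inequality concludes the proof.
\end{proof}

{\em Step 4: The mixed term.} Let $\Xi\in A(Y)$, with multipliers $M_k$. By \eqref{5.N}, \eqref{4.weak}, and
summation by parts,
\begin{align*}
  (W',Y)&={\sum}'N_k\,\mu_k(Y)+\Big(\int_\R\psi_k\big(P\cdot P-f'\cdot\na\big)X\,d\xi,\,Y\Big),\\
  -(\Xi,W)&={\sum}'M_k\,\mu_k(W)+(v\cdot DW,Y)-{\sum}'g_k(Y)\cdot g_k(W).
\end{align*}
At every $(x,k)$, Lemma \ref{lem.N} and \eqref{2.M} imply that
$$
  N_k\,\mu_k(Y)+M_k\,\mu_k(W)\ge2\big(N_k\mu_k(W)\,M_k\mu_k(Y)\big)^{1/2}\ge2\,\Gamma_k\cdot g_k(Y).
$$
The remaining terms are linear in $Y$. Set $P_j=\sigma_j^\top D$ and
$\bar\psi_j=\frac12(\psi_j+\psi_{j+1})$, so that $g_j(W)=\int_\R\bar\psi_jP_jX\,d\xi$. This integral and
the one defining $\Gamma_j$ vanish for $j=0$ and $j=K$, because $\delta+\ell<\frac14$. We may therefore sum by parts in
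$\sum'g_j(Y)\cdot(2\Gamma_j-g_j(W))$ without special terms at $k=1$ and $k=K$. The result is
\begin{equation}\label{5.mixed}
  (W',Y)-(\Xi,W)\ge(R,Y),\qquad R_k=\int_\R\big(\psi_k(v_k\cdot D-f'\cdot\na)+S_k\big)X\,d\xi,
\end{equation}
where
$$
  S_k=\psi_kP\cdot P-\sum_{j=k-1}^k\Big(m_jP_j\cdot P-\frac12\bar\psi_jP_j\cdot P_j\Big).
$$

\begin{lemma}[Estimation of the residual]\label{lem.R}
It holds that $\|R\|_\infty\le C$ and $\|R\|_1\le C\Omega$.
\end{lemma}

\begin{proof}
We show that $R$ has the form required in Lemma \ref{lem.av} with $c=0$ and $\lambda=C$. The functions
$\psi_k$, $m_j$, and $\bar\psi_j$ for $j=k-1,k$ are bounded by $C/\delta$ and supported in
$|\xi-k\ell|\le3\delta$. On this set,
$$
  |v_k-f'(\xi)|+|\sigma_k-\sigma(\xi)|\le C\delta^\theta=C\eps.
$$
The convective part is $v_k\cdot(D-\na)+(v_k-f')\cdot\na$. By \eqref{5.L}, it contributes
$\lambda\le C(1+\eps\cdot\eps^{-1})$. This finishes the proof if $\sigma\equiv0$.

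Now let $\nu=2$. For fixed $\xi$, the operators $P$ and $P_j$ have constant coefficients and commute. We complete
the square:
\begin{align*}
  S_k={}&\psi_k(P-P_k)\cdot(P-P_k)\\
  &+(2\psi_k-m_{k-1}-m_k)P_k\cdot P+\big(\tfrac12(\bar\psi_{k-1}+\bar\psi_k)-\psi_k\big)P_k\cdot P_k\\
  &+m_{k-1}(P_k-P_{k-1})\cdot P+\tfrac12\bar\psi_{k-1}\big(P_{k-1}\cdot P_{k-1}-P_k\cdot P_k\big).
\end{align*}
Since $P-P_k=(\sigma(\xi)-\sigma_k)^\top\na-\sigma_k^\top(D-\na)$, the first line contributes
$\lambda\le C(\eps\cdot\eps^{-1}+1)^2$ by \eqref{5.L}.

For the second line, observe that $\psi_k$, $\frac12(\kappa_{k-1}+\kappa_k)$, and
$\frac12(\bar\psi_{k-1}+\bar\psi_k)$ are averages of $\varphi_\delta(\cdot-\xi)$ over intervals of length
at most $3\ell$, with weights that are symmetric about $(k-\frac12)\ell$. They thus differ by at most
$C\ell^2\delta^{-3}$. Likewise, $\widehat\kappa_j$ is an average that is symmetric about $j\ell$, and
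$|m_j-\kappa_j|\le|\widehat\kappa_j-\kappa_j|\le C\ell^2\delta^{-3}$. The second line therefore contributes
$\lambda\le C\ell^2\delta^{-2}\eps^{-2}\le C$, because $\ell\le\delta^2$ and $\delta\le\eps$.

In the third line, $|\sigma_k-\sigma_{k-1}|\le C\ell^\theta\le C\eps^2$, which again gives $\lambda\le C$.
All kernels have integral zero by \eqref{5.L}.
\end{proof}

{\em Step 5: End of the proof.} We use $(\Xi,Y)=0$ from Lemma \ref{lem.A}, inequality \eqref{5.mixed}, and
$0\le W\le1$:
\begin{align*}
  (\Xi+W',Y-W)&\ge(R,Y-W)+(R,W)-F'\\
  &\ge-\|Y-W\|^2-\tfrac14\|R\|_\infty\|R\|_1-\|R\|_1-F'.
\end{align*}
By Lemma \ref{lem.R}, this is \eqref{3.a} with $C\Omega$ in place of $\Omega$. Since $Y^0$ is the orthogonal
projection of $\chi(0)$ onto $\HH$, estimate \eqref{5.W} gives
$$
  \|Y^0-W(0)\|^2\le\|\chi(0)-W(0)\|^2\le\|\chi(0)-W(0)\|_1\le C\Omega.
$$
Proposition \ref{prop.time} and \eqref{5.W} now show that $\|Y^n-\chi(t_n)\|^2\le C\Omega$.

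Wherever $\mathbf 1_{\{Y^n>1/2\}}$ differs from $\chi(t_n)$, we have $|Y^n-\chi(t_n)|\ge\frac12$. Hence
$$
  |u^n-u(t_n)|\le\int_0^1\big|\mathbf 1_{\{Y^n>1/2\}}-\chi(t_n)\big|d\xi\le4\int_0^1(Y^n-\chi(t_n))^2d\xi.
$$
Integration over $\T^d$ gives \eqref{2.est}. The remaining claims of Theorem \ref{thm.rate} follow from
$\omega(\eps)\le\eps|u_0|_{BV}$. \qed


\section{Computational cost}\label{sec.cost}

We prove Corollary \ref{coro.cost}. If $\sigma=0$, then $A-v\cdot D$ is the normal cone map of the set
$\{Y\in\HH:Y_1\ge\cdots\ge Y_K\}$. The orthogonal projection $\Pi$ onto this set is an isotonic regression at each grid
point. The pool-adjacent-violators algorithm computes it with $O(K)$ operations per grid point \cite{BeCh90}.
For any $\lambda>0$, the solution to \eqref{4.stage} is the fixed point of
$$
  Z\mapsto\Pi\big(Z-\lambda(a^{-1}(Z-Uy^n)+\tau v\cdot DZ)\big),
$$
where $\Pi$ and $v\cdot D$ act on each stage. Since $\tau=h$, the linear map $a^{-1}+\tau v\cdot D$ is bounded
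and strongly monotone, uniformly in $h$, in the weighted scalar product of Section \ref{sec.ex}. For a small
fixed $\lambda$, the iteration is therefore a contraction whose constant is less than one and independent of $h$. One sweep
costs $O(h^{-d-1})$ operations.

Testing \eqref{4.stage} with $Z$ and using Lemma \ref{lem.A}, we find that $\|Z^n\|\le C\|y^n\|_G$. Starting from
zero, $O(\log(1/h))$ sweeps determine $Z^n$, and with it $y^{n+1}=Vy^n+ba^{-1}(Z^n-Uy^n)$, up to an error
$h^2\|y^n\|_G$. The exact step is nonexpansive and maps zero to zero. Consequently, the computed values stay bounded,
and after $T/h$ steps they differ from the exact discrete solution by $O(h)$ in the G-norm. This adds $O(h^2)$ to the right-hand side of
\eqref{2.est}. The total number of operations is $O(h^{-d-2}\log(1/h))$. \qed


\begin{appendix}
\section{Conservation laws on unstructured meshes}

For $\sigma=0$, the grid need not be uniform. Let $\T^d$ be partitioned into cells of positive measure. Assume that each
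cell carries a node $x$ and lies in the ball of radius $c_0h$ about $x$, where $c_0h<\frac12$. Define $\HH$ as
before, with these cells. Let $D_j\phi(x)=\sum_{x'}d_j(x,x')\phi(x')$ be skew-symmetric with respect to the cell
measures and exact on polynomials of degree at most $p\ge1$. Suppose that $d_j(x,x')=0$ for $|x-x'|>c_0h$ and that
$\sum_{x'}|d_j(x,x')|\le c_0/h$. Diagonal-norm summation-by-parts operators on simplices, such as those of \cite{HDZ16}, are
designed to have these properties.

\begin{proposition}
Under these assumptions and for $\sigma=0$, Theorem \ref{thm.struct} and estimate \eqref{2.est} remain valid, with
a constant that also depends on $c_0$.
\end{proposition}

\begin{proof}
We replace the weight $h^d$ in all sums by the cell measures. Section \ref{sec.ex} uses only that $D_j$ is
skew-symmetric and annihilates constants. Lemma \ref{lem.av} uses only that each cell lies within distance
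$C\eps$ of its node. Since $S_k=0$, estimate \eqref{5.L} is needed only for $L=\pa_j$ and $L=D_j-\pa_j$. By
Taylor's formula,
$$
  \big|(D_j-\pa_j)[\rho_\eps(\cdot-y)](x)\big|\le Ch^p\sup_{|x'-x|\le c_0h}|\na^{p+1}\rho_\eps(x'-y)|
  \le Cw_\eps(x-y).
$$
The integral of this kernel with respect to $y$ vanishes because $D_j1=0$. The rest of Section \ref{sec.rate} is unchanged.
\end{proof}
\end{appendix}


\end{document}
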